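\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand\bR{\mathbb{R}}
\newcommand\bZ{\mathbb{Z}}
\newcommand\cA{\mathcal{A}}
\newcommand\cD{\mathcal{D}}
\newcommand\one{\mathbf{1}}
\DeclareMathOperator*{\osc}{osc}

\begin{document}

\title[The parabolic H\"older exponent]
{The best H\"older exponent for parabolic equations
with measurable coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider nondivergence form parabolic equations in $d\geq2$ space
variables with measurable coefficients and a large ellipticity ratio $K$.
We prove that the best exponent $\alpha$ in the Krylov--Safonov H\"older
estimate satisfies $\log(1/\alpha)\asymp K^{d^{2}/(d+1)}$.
This order is attained by equations without mixed derivatives.
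It shows that in every dimension $d\geq 2$ parabolic equations have much
less regularity than elliptic ones with the same ratio.
\end{abstract}

\maketitle

Fix an integer $d\geq2$ and a number $K\geq1$. We deal with operators
\begin{equation}\label{L}
L=\partial_{t}+a^{ij}(t,x)D_{ij},\qquad t\in\bR,\quad x\in\bR^{d},
\end{equation}
where repeated indices are summed and $a=(a^{ij})$ is a symmetric matrix
with eigenvalues in $[1,K]$. Write $B_{r}=\{|x|<r\}$ and
$C_{r}=(0,r^{2})\times B_{r}$. By the theorem of Krylov and Safonov
\cite{KS}, there are $\alpha>0$ and $M$, depending only on $d$ and $K$,
such that the solutions of $Lu=0$ in $C_{1}$ satisfy
\begin{equation}\label{holder}
\osc_{C_{r}}u\leq Mr^{\alpha}\osc_{C_{1}}u,\qquad 0<r\leq1.
\end{equation}
The regularity theory of fully nonlinear equations rests on this theorem,
and the measure estimate behind it is also the source of the
$L_{\gamma}$-estimates of $Du$ and $D^{2}u$ in \cite{Kr12}.

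Let $\alpha(d,K)$ be the supremum of those $\alpha\leq1$ for which
\eqref{holder} holds, with some $M=M(d,K,\alpha)$, whenever $a$ and $u$
are smooth in $\bar C_{1}$. The purpose of this article is to show that
for large $K$
\begin{equation}\label{answer}
\log\frac{1}{\alpha(d,K)}\asymp K^{d^{2}/(d+1)}
\end{equation}
(see Theorem \ref{main}). In the plane the right-hand side is $K^{4/3}$.

Safonov \cite{Sa88} showed that the exponent tends to zero as
$K\to\infty$ already for elliptic equations if $d\geq3$, and Silvestre
\cite{Si} did the same for parabolic equations if $d=2$. These examples
do not determine the rate. For ratios close to one see \cite{KL}.
For elliptic equations Mooney \cite{Mo} proved that the exponent is at
least $\exp(-NK^{d-1})$ with $N=N(d)$. Since
$d^{2}/(d+1)=d-1+1/(d+1)$, it follows from \eqref{answer} that this bound
fails for parabolic equations in all dimensions $d\geq2$, and that for
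large $K$ the parabolic exponent is smaller than any given power of the
elliptic one. For divergence form elliptic equations and $d\geq3$ the
order is $K^{1/2}$. Its sharpness was recently proved by Guerra \cite{Gu}.

The estimate of $\alpha(d,K)$ from below follows from a weak Harnack
inequality (Theorem \ref{growth}). As in \cite{Mo}, we use paraboloids of
all openings and no covering lemma. The power in \eqref{answer} appears
when the speed of the paraboloids is chosen to balance two kinds of
contact points.

Most of the article is devoted to the estimate from above (Theorem
\ref{example}). We construct two disjoint, finely interlaced sets which
the corresponding diffusion process is very unlikely to leave. The idea
that two traps give an exponentially small exponent is also behind the
example in \cite{Gu}, where they are the wells of an explicit potential.
Our traps are built by an iteration over many scales. It uses successive
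one-dimensional oscillations, which are standard in convex integration
\cite{MS,CFM}, and the possibility of making second derivatives grow
faster than the scale decreases, which was exploited by Le, Sun, and Tran
\cite{LST}. It also uses periodic correctors, familiar from the examples
of nonuniqueness (see \cite{Sa99}), which we estimate by the method of
Cordes \cite{Co}.

By $N$ we denote various constants, which depend only on $d$ unless
something else is indicated.

\section{Main results. Estimating the exponent from below}

\begin{theorem}\label{main}
There is $N=N(d)$ such that for all $K\geq N$
$$
\exp\big(-NK^{d^{2}/(d+1)}\big)\leq\alpha(d,K)
\leq\exp\big(-N^{-1}K^{d^{2}/(d+1)}\big).
$$
\end{theorem}

Multiplying $a$ by a constant amounts to changing the unit of time, which
affects only $M$ in \eqref{holder}. Hence $[1,K]$ can be replaced with any
interval having the same ratio of endpoints. The right one turns out to be
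$[q^{-d},q]$ with $q^{d+1}=K$. Throughout the article
$$
J=q^{d^{2}}.
$$
Theorem \ref{main} is a consequence of the following two results.

\begin{theorem}\label{growth}
Let $q\geq1$ and let the eigenvalues of $a$ lie in $[q^{-d},q]$. Suppose
that $u$ is smooth, $u\geq0$, and $Lu\leq0$ in $[0,2]\times\bar B_{7}$,
and that $u\leq1$ at some point of $\bar C_{1/2}$. Then, with
$Q=(1,2)\times B_{1}$,
\begin{equation}\label{weak}
|Q\cap\{u>\tau\}|\leq N\tau^{-1/(NJ)},\qquad\tau>0.
\end{equation}
\end{theorem}

\begin{theorem}\label{example}
For each $q\geq N(d)$ there are functions $a_{1},\dots,a_{d}$, smooth in
$\{t\geq0\}\setminus\{(0,0)\}$, such that
$$
N^{-1}q^{-d}\leq a_{i}\leq Nq,\qquad a_{i}(4t,2x)=a_{i}(t,x),
$$
and the equation $\partial_{t}u+\sum_{i}a_{i}D_{ii}u=0$ has a bounded,
nonconstant, complex-valued classical solution in $C_{1}$ satisfying
$$
\osc_{C_{r}}u=r^{\alpha}\osc_{C_{1}}u,\qquad r=1,\tfrac12,\tfrac14,\dots,
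$$
with some $\alpha\leq e^{-J/N}$.
\end{theorem}

{\bf Proof of Theorem \ref{main}}. Let $q^{d+1}=K$, and let $Lu=0$ and
$0\leq u\leq1$ in $\bar C_{7}$. One of the functions $u$, $1-u$ is at
least $1/2$ on half of $Q$. By Theorem \ref{growth}, applied to its
multiples, this function is at least $e^{-NJ}$ in $C_{1/2}$. Thus the
oscillation of any solution over $C_{1/2}$ is at most $1-e^{-NJ}$ times
its oscillation over $C_{7}$. Iteration gives the first inequality.

For the second one choose $q$ from $N^{2}q^{d+1}=K$, with $N$ as in
Theorem \ref{example}, and take $u$ from that theorem. Suppose that
\eqref{holder} holds with an exponent $\alpha'$. Apply it to the real and
imaginary parts of $u(\varepsilon+t/4,x/2)$, which solve an equation with
coefficients smooth in $\bar C_{1}$, and let $\varepsilon\downarrow0$.
This gives $\alpha'\leq e^{-J/N}$. \qed

\begin{remark}
The first half of this proof, together with Theorem \ref{example}, shows
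that the order $1/J$ of the exponent in \eqref{weak} is the best possible
if the factor $N$ is to be independent of $q$. Likewise, the constant in
the parabolic Harnack inequality is at least $e^{J/N}$ for large $q$,
because the H\"older exponent is bounded below by a multiple of its
reciprocal.
\end{remark}

{\bf Proof of Theorem \ref{growth}}. We start with the classical barrier
(cf.~\cite{KS}). Take $t_{0}\in[1/2,2]$, $y\in\bar B_{1}$, $r\in(0,1]$,
and for $t\in[0,t_{0}]$ set
$$
\rho^{2}=r^{2}+16(t_{0}-t),\quad \xi=1-|x-y|^{2}/\rho^{2},\quad
\psi=\rho^{-2\beta}\xi^{2}.
$$
On the set where $\xi>0$ we have $|x|<7$ and
$$
\rho^{2\beta+2}L\psi\geq16\beta\xi^{2}-(40+4dq)\xi+8q^{-d}\geq0,
$$
provided that $\beta=Nq^{d+2}$ with an appropriate $N$. In $\bar C_{1/2}$
we have $\rho\leq6$ and $\xi\geq7/16$. Therefore the maximum principle
yields
\begin{equation}\label{dense}
\min_{|x-y|\leq r}u(t_{0},x)\leq6(6/r)^{2\beta}\leq\tau r^{2},
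\quad\text{where}\quad\tau=(6/r)^{b},\quad b=2\beta+3.
\end{equation}
Note that $b\leq NJ$, because $d+2\leq d^{2}$.

Let $r\leq1/2$, keep this relation between $\tau$ and $r$, and define
$$
A_{\tau}=Q\cap\{u\leq\tau,\ \partial_{t}u\geq-\tau,\
D^{2}u\geq-2\tau I\}.
$$
For $1+2r^{2}<s<2$ and $|y|<1-2r$ let $P=\tau(s-t-|x-y|^{2})$, and let
$t\leq2$ be the largest time at which $u(t,x)\leq P(t,x)$ for some $x$.
By \eqref{dense} we have $t\geq s-2r^{2}$. Since $u\geq0$, we also have
$t\leq s$ and $|x-y|^{2}\leq2r^{2}$. At later times $u>P$. It follows that
$(t,x)\in A_{\tau}$ and
$$
y=x+\frac{Du}{2\tau},\qquad
s=t+\frac{u}{\tau}+\frac{|Du|^{2}}{4\tau^{2}}.
$$
This is the usual parabolic contact map (cf.~\cite{Kr76,Wa}). Since
$ds=(1+\partial_{t}u/\tau)\,dt+2(y-x)\cdot dy$, the area formula gives
\begin{equation}\label{area}
|Q|-Nr\leq\int_{A_{\tau}}\Pi_{\tau}\,dxdt,\qquad
\Pi_{\tau}:=\Big(1+\frac{(\partial_{t}u)^{+}}{\tau}\Big)
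\prod_{i=1}^{d}\Big(1+\frac{\nu_{i}^{+}}{2\tau}\Big),
\end{equation}
where $\nu_{i}$ are the eigenvalues of $D^{2}u$.

We claim that $\Pi_{\tau}\leq NJ$ on $A_{\tau}$. If all $\nu_{i}\geq0$,
then $Lu\leq0$ implies that $\partial_{t}u\leq0$ and
$\nu_{i}\leq q^{d}\tau$, so that $\Pi_{\tau}\leq N(q^{d})^{d}$.
Otherwise at most $d-1$ eigenvalues are positive, and $Lu\leq0$ implies
that $\partial_{t}u\leq Nq\tau$ and $\nu_{i}\leq Nq^{d+1}\tau$. Then
$\Pi_{\tau}\leq Nq(q^{d+1})^{d-1}$. Both bounds equal $NJ$, which explains
the choice of the interval $[q^{-d},q]$.

Now let $\tau_{j}=12^{b}2^{j}$, which corresponds to $r=2^{-1-j/b}$. Put
$F_{j}=|Q\setminus A_{\tau_{j}}|$ for $j\geq0$ and $F_{-1}=|Q|$. The sets
$A_{\tau}$ increase with $\tau$, and $\Pi_{\tau}$ is a convex function of
$1/\tau$ which equals $1$ at zero. Hence
$\Pi_{\tau_{j}}\leq1+NJ2^{i-j}$ on $A_{\tau_{i}}$ for $i\leq j$, and
\eqref{area} implies that
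$$
F_{j}\leq N2^{-j/b}+NJ\sum_{i=0}^{j}2^{i-j}(F_{i-1}-F_{i}).
$$
Take $0<\varepsilon\leq1/(4b)$ and set
$S_{n}=\sum_{j=0}^{n}e^{\varepsilon j}F_{j}$. Summing by parts, we get
$$
S_{n}\leq Nb+NJ\big(|Q|+(e^{\varepsilon}-1)S_{n}\big).
$$
If $\varepsilon=1/(N'J)$ with a large $N'=N'(d)$, this gives
$S_{n}\leq NJ$. Since $F_{j}$ decreases, we conclude that
$F_{n}(e^{\varepsilon n}-1)\leq N$, so that
$F_{n}\leq Ne^{-\varepsilon n}$. Finally, $u\leq\tau_{n}$ on
$A_{\tau_{n}}$ and $12^{b\varepsilon}\leq N$, and \eqref{weak} follows.
\qed

\section{Pairs of supersolutions}

From now on $q$ is large. How large may depend on $d$ and on the
parameters $\Theta$, $A$, and $\bar\ell$ which appear below. We set
$$
h=\lfloor q^{1/20}\rfloor,\qquad\sigma_{0}=(\log q)^{11}.
$$
Points of $\bR^{d+1}$ are denoted by $z=(t,x)$, and the distance between
them is $\max(|t-t'|^{1/2},|x-x'|)$. The open $r$-neighborhood of a set
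$E$ is denoted by $E^{(r)}$. A {\em cube of side} $s$ is a translate of
$[0,s^{2}]\times[0,s]^{d}$. Put
$$
\cD\varphi=(\cD_{0}\varphi,\dots,\cD_{d}\varphi)
=(\partial_{t}\varphi,D_{11}\varphi,\dots,D_{dd}\varphi).
$$
To {\em insert\/} a function $\psi$, given on the unit cube, into a cube
of side $s$ means to add the corresponding translate of
$s^{2}\psi(t/s^{2},x/s)$. This scaling preserves the values of $\cD\psi$.

For vectors $\lambda=(\lambda_{0},\dots,\lambda_{d})$ inequalities are
understood entrywise, $|\lambda|=\max_{i}|\lambda_{i}|$, and
$\one=(1,\dots,1)$. For $\ell\geq1$ let
$$
\cA_{\ell}=\{a=(1,a_{1},\dots,a_{d}):
\ell^{-1}q^{-d}\leq a_{i}\leq\ell q\}.
$$
If $\lambda$ has a negative entry, we define
$$
m(\lambda)=-\min_{i}\lambda_{i},\qquad
\sigma(\lambda)=|\lambda|/m(\lambda),
$$
$$
\kappa(\lambda)=\min\{\ell\geq1:a\cdot\lambda\leq0
\text{ for some }a\in\cA_{\ell}\}.
$$
Thus a bound on $\kappa(\cD u)$ says that $u$ is a supersolution of an
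equation of the kind required in Theorem \ref{example}. When the entries
of $\lambda$ decrease, $m$ can only increase, while $\sigma$ and $\kappa$
can only decrease.

When constant factors do not matter, we estimate $\kappa$ by means of
$$
X(\lambda)=\max\big(\lambda_{0}^{+},\,q^{-d}\max_{i\geq1}\lambda_{i}^{+}\big),
\qquad
Y(\lambda)=\max\big(\lambda_{0}^{-},\,q\max_{i\geq1}\lambda_{i}^{-}\big).
$$
Namely,
\begin{equation}\label{XY}
X\leq(d+1)\kappa^{2}Y,\qquad\kappa\leq1+(d+1)X/Y,\qquad m\leq Y\leq qm.
\end{equation}
The first inequality follows from $a\cdot\lambda\leq0$. For the second one
take $a_{j}$ as large as possible if $Y=q\lambda_{j}^{-}$ with $j\geq1$,
and take the other $a_{i}$ as small as possible. In particular,
$|\lambda|\leq q^{d+2}m(\lambda)$ if $\kappa(\lambda)$ is bounded by a
constant.

A smooth vector function $\lambda(z)$ with $m(\lambda)>0$ will be called
an {\em $R$-regular field\/} if for all $i$
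$$
|D\lambda_{i}|\leq Rm(\lambda),\qquad
|\partial_{t}\lambda_{i}|\leq R^{2}m(\lambda).
$$
Within distance $\varepsilon/R$ of $z$, where $\varepsilon\leq1/10$, such
a field differs from $\lambda(z)$ by at most $3\varepsilon m(\lambda(z))$.
A parabolic dilation reduces any $R$ to $R=1$.

\begin{lemma}\label{select}
Let $\lambda$ be $1$-regular within distance $1$ of $z$, let
$\kappa(\lambda(z))\leq\ell\leq\bar\ell$, and let
$1/J\leq\varepsilon\leq1/10$. Then there is
$a\in\cA_{\ell(1+3\varepsilon)}$ such that within distance
$q^{-d-3}/J$ of $z$
\begin{equation}\label{slack}
a\cdot\lambda\leq-\frac{\varepsilon}{4}\|\lambda\|_{a},
\quad\text{where}\quad\|\lambda\|_{a}=\sum_{i=0}^{d}a_{i}|\lambda_{i}|.
\end{equation}
If $\sigma(\lambda(z))\leq q^{1/2}$, one can take $a\in\cA_{1}$.
\end{lemma}

Proof. Take $a\in\cA_{\ell}$ with $a\cdot\lambda(z)\leq0$. Multiply each
$a_{i}$ by $1-\varepsilon\operatorname{sign}\lambda_{i}(z)$ and divide the
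resulting vector by its zeroth entry. This gives \eqref{slack} at $z$ with
$\varepsilon/2$ in place of $\varepsilon/4$.

If $\sigma(\lambda(z))\leq q^{1/2}$, choose instead $j$ with
$\lambda_{j}(z)=-m(\lambda(z))$. Let $a_{j}=q$ in case $j\geq1$, and let
$a_{i}=q^{-d}$ for the other $i\geq1$. Then $a_{j}|\lambda_{j}|$ is at
least twice the sum of the other terms of $\|\lambda\|_{a}$, so that
$a\cdot\lambda\leq-\|\lambda\|_{a}/3$ at $z$.

In both cases $\|\lambda\|_{a}\geq q^{-d-1}m(\lambda)$ and
$|a|\leq2\bar\ell q$, and the assertion follows from the regularity of
$\lambda$. \qed

\smallskip
Condition \eqref{slack} is linear in $a$. Hence it is preserved when such
vectors are glued together by a partition of unity.

The next lemma is one step of our construction. It increases $m$ at
{\em every\/} point of a given set for one of two fields, at a small cost
in $\kappa$. It is essential that $N_{0}$ does not depend on $\Theta$.

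\begin{lemma}\label{step}
There are $\ell_{0},N_{0}\geq1$ depending only on $d$, and for each
$\Theta\geq1$ there is $N_{\Theta}=N(d,\Theta)$, such that the following
holds. Let $E$ be compact and $\ell\in[\ell_{0},2\ell_{0}]$. Let
$\lambda^{1},\lambda^{2}$ be $R$-regular fields in $E^{(3/R)}$ with
$\kappa(\lambda^{k})\leq\ell$, and assume that
$\min_{k}\sigma(\lambda^{k})\leq\sigma_{0}^{2}$ on $E$. Then there are
$\varphi^{k}\in C_{0}^{\infty}(E^{(2/R)})$ such that the fields
$\mu^{k}=\lambda^{k}+\cD\varphi^{k}$ are $e^{N_{0}h}R$-regular and

{\rm(a)} $\kappa(\mu^{k})\leq\ell+N_{\Theta}h/J$ and
$m(\mu^{k})\geq q^{-N_{0}}m(\lambda^{k})$ for $k=1,2$;

{\rm(b)} $\min_{k}\sigma(\mu^{k})\leq\sigma_{0}^{2}$ wherever
$\min_{k}\sigma(\lambda^{k})\leq\sigma_{0}$;

{\rm(c)} at each point of $E$ we have
$\min_{k}\sigma(\mu^{k})\leq\sigma_{0}$ and, for at least one $k$,
$m(\mu^{k})\geq q^{-N_{0}}e^{\Theta h}m(\lambda^{k})$.
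\end{lemma}

The proof occupies Sections \ref{sec3} and \ref{sec4}. First we show what
the lemma gives when it is iterated. Put
$$
\rho=t+|x|^{2},\qquad\delta(t,x)=(4t,2x),\qquad
\Omega=\{t>-|x|^{2}/2\},
$$
$$
E_{1}=\{t\geq0,\ 1\leq\rho\leq2\},\qquad
E_{2}=\{t\geq0,\ 2\leq\rho\leq4\}.
$$

\begin{theorem}\label{pair}
For each $A\geq1$ there is $N=N(d,A)$ such that for $q\geq N$ one can find
$R\geq e^{J/N}$ and $\delta$-invariant functions
$\varphi^{1},\varphi^{2}\in C^{\infty}(\Omega)$ with the following
properties. The fields $\lambda^{k}=\cD(\varphi^{k}-\log\rho)$ are
$R$-regular in $\Omega'=\Omega\cap\{1/4<\rho<16\}$, satisfy
$\kappa(\lambda^{k})\leq2\ell_{0}$, and
$$
\max\big(m(\lambda^{1}),m(\lambda^{2})\big)\geq R^{A}
\quad\text{on}\quad E_{1}\cup E_{2}.
$$
\end{theorem}

Proof. Start with $\varphi^{1}=\varphi^{2}=0$. The entries of
$\cD(-\log\rho)$ are $-1/\rho$ and $-2/\rho+4(x^{i})^{2}/\rho^{2}$. Hence
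$m\geq1/\rho$, $\sigma\leq6$, $\kappa=1$, and the fields are
$R_{0}$-regular in $\Omega'$ with $R_{0}=R_{0}(d)$. We take $R_{0}$ so
large that each $E_{i}^{(3/R_{0})}$ lies in $\Omega'$ and is disjoint from
its images under the nonzero powers of $\delta$.

Apply Lemma \ref{step} alternately to $E_{1}$ and $E_{2}$, each time
extending the new perturbations to $\delta$-invariant functions. Then
always $\lambda^{k}\circ\delta=\lambda^{k}/4$, so that $\sigma$ and
$\kappa$ are $\delta$-invariant. The extension costs at most a factor $4$
in the constant of regularity in $\Omega'$. Before a step on one of the
two sets, $\min_{k}\sigma(\lambda^{k})$ is at most $\sigma_{0}^{2}$ on
this set and at most $\sigma_{0}$ on the other one. By (b) and (c), after
the step the same is true with the sets interchanged. By (a) we can
therefore make $2n$ steps, where $n=\lfloor J/(2N_{\Theta}h)\rfloor$,
while keeping $\kappa\leq2\ell_{0}$.

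The final fields are $R$-regular with $R=e^{(2N_{0}+3)hn}$. At each point
of $E_{1}\cup E_{2}$ two consecutive steps multiply
$m(\lambda^{1})m(\lambda^{2})$ by at least
$q^{-4N_{0}}e^{\Theta h}\geq e^{(\Theta-1)h}$. If
$\Theta=2A(2N_{0}+3)+2$, the final value of this product is at least
$R^{2A}$. \qed

\section{Growth outside a small set}\label{sec3}

Here we show that a constant vector with small $\sigma$ can be made very
negative outside a set of measure of order $h/J$. The first task is just
to make all entries negative. Let $M_{0}=6\cdot2^{d}$ and let $Q_{0}$ be
the open unit cube.

\begin{lemma}\label{clean}
Let $\xi$ be a vector with $m(\xi)=1$, each entry of which either equals
$-1$ or is at least $M_{0}$. Assume that $\xi_{0}\leq q$ and
$\xi_{i}\leq q^{d}$ for $i\geq1$, and set
$Z(\xi)=\prod_{i}\max(1,\xi_{i})$. Then there is
$\psi\in C_{0}^{\infty}(Q_{0})$ such that $\mu=\xi+\cD\psi$ satisfies
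$$
\kappa(\mu)\leq N,\qquad m(\mu)\geq1/2,\qquad
|D\mu|+|\partial_{t}\mu|\leq e^{h},
$$
and $\mu\leq-\one$ on a family of nonoverlapping cubes with sides at least
$e^{-h}$ and total measure at least $1-NZ(\xi)/J$.
\end{lemma}

Proof. {\em Step 1}. We first describe a random sequence of vectors
starting from $\xi$. It proceeds in rounds $n=1,2,\dots$. In round $n$
each entry in turn is replaced with a random one, which has the old value
as its conditional mean and takes the values $-M_{0}^{n}$ and
$M_{0}^{n}H$. For entry $0$ we take $H=q$. For the other entries, called
spatial, we take $H=q^{d}$ as long as no replacement of entry $0$ has
produced a positive value (the {\em low regime\/}), and $H=q^{d+1}$ ever
after (the {\em high regime\/}). If the old value is $M_{0}^{n-1}\eta$,
then $-1\leq\eta\leq H$, and the new one is positive with probability
\begin{equation}\label{prob}
(1+\eta/M_{0})/(1+H).
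\end{equation}

The order is as follows. If $\xi_{0}>0$, entry $0$ goes first in every
round, and otherwise it goes last. Among the spatial entries, those which
are positive at the beginning of the round go first.

Call the replacement of entry $i$ {\em safe\/} if

(i) some spatial entry other than the $i$th is negative, or

(ii) $i\geq1$, the regime is low, and entry $0$ is negative.

\noindent
We stop with failure if the next replacement is not safe. We stop with
success if all entries are negative when a round is due to begin. For a
safe replacement in round $n$ let $\bar\lambda$ be the larger of its two
outcomes. In both cases (i) and (ii),
\begin{equation}\label{safe}
m(\bar\lambda)\geq M_{0}^{n-1},\qquad
X(\bar\lambda)\leq M_{0}Y(\bar\lambda).
\end{equation}

{\em Step 2}. We estimate the probability of failure. To an entry which
has been replaced $n$ times and equals $M_{0}^{n}\eta$ assign the weight
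$\max(1,\eta)$, with one exception: in the high regime a negative entry
$0$ has weight $q/M_{0}$. Let $Z\geq1$ be the product of the weights.

By \eqref{prob}, the mean weight of an entry after its replacement is at
most $2+\eta^{+}/M_{0}$. For entry $0$ in the high regime the bound is
$q/M_{0}+1+\eta^{+}/M_{0}$, and there $\eta\in\{-1,q\}$. In all cases the
replacement multiplies the conditional mean of $Z$ by at most $2$ if the
entry was negative, and by at most $3/M_{0}$ if it was positive. Each round
begins with a positive entry, and $2^{d}\cdot3/M_{0}=1/2$. Hence the
expectation of $Z$ at the beginning of round $n$, taken over the event
that this round begins, is at most $2^{1-n}Z(\xi)$. At any moment of this
round the corresponding expectation is at most $2^{d+2-n}Z(\xi)$.

We claim that $Z\geq J/M_{0}$ at the moment of failure. Suppose that the
replacement of entry $0$ is not safe. Then all spatial entries are
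positive. This cannot be the very first replacement, since $m(\xi)=1$.
Thus all spatial entries have been replaced, and $Z\geq(q^{d})^{d}=J$.

Suppose next that the replacement of a spatial entry $i$ is not safe.
Because of the order chosen, in the low regime entry $0$ is negative
whenever a spatial entry is to be replaced. Thus the regime is high. The
previous replacement was then safe by (i) and left a negative spatial
entry, which can only be the $i$th one. The other $d-1$ spatial entries
are positive. Since positive entries go first, all of them have already
been replaced in this round, and this was done in the high regime. Hence
$Z\geq(q/M_{0})(q^{d+1})^{d-1}=J/M_{0}$, as claimed.

By Chebyshev's inequality, success occurs within
$\lceil\log_{2}J\rceil$ rounds with probability at least $1-NZ(\xi)/J$.
We stop after that many rounds in any case.

{\em Step 3}. Consider a safe replacement of entry $i$ of a vector
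$\lambda$ in round $n$. Put $\varepsilon=\lceil J\rceil^{-2}$. Take a
$1$-periodic step function of one variable, with two steps per period,
distributed as the increment of entry $i$, and mollify it with radius
$\varepsilon$. The result has mean zero, so we can write it as $P'$ if
$i=0$ and as $P''$ if $i\geq1$, where $P$ is periodic with mean zero. Let
$\chi\in C_{0}^{\infty}(Q_{0})$ be a standard cut-off function equal to
$1$ on $[\varepsilon,1-\varepsilon]^{d+1}$. Set
$\psi=\chi\varepsilon^{4}P(t/\varepsilon^{4})$ or
$\psi=\chi\varepsilon^{4}P(x^{i}/\varepsilon^{2})$, respectively.

The terms of $\cD\psi$ which contain derivatives of $\chi$ are bounded by
$N\varepsilon q^{d+1}M_{0}^{n}\leq q^{-2}M_{0}^{n-1}$. Therefore
$$
\lambda+\cD\psi\leq\bar\lambda+q^{-2}M_{0}^{n-1}\one,
$$
and by \eqref{safe} and \eqref{XY} this field has $\kappa\leq N$ and
$m\geq1/2$. Divide $Q_{0}$ into cubes of side $\varepsilon^{3}$, and
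retain those on which $\chi=1$ and the step function is unaffected by the
mollification. On each of them $\lambda+\cD\psi$ equals one of the two
outcomes. The measure occupied by each outcome does not exceed its
probability, and the measure lost is at most $N\varepsilon$.

Insert into each retained cube the function corresponding to the next
replacement, and continue until the sequence stops. There are at most
$N\log q$ generations, so the total measure lost is at most $1/J$. All
sides are at least $\exp(-N\log^{2}q)$, and the first derivatives of the
resulting field are at most $\exp(N\log^{2}q)\leq e^{h}$. The cubes
corresponding to success form the required family. \qed

\smallskip
For $j=0,\dots,d$ let $\xi^{(j)}$ be the vector whose $j$th entry is $-1$
and whose other entries equal $\sigma_{0}^{3}$.

\begin{lemma}\label{block}
For each $\Theta\geq1$ there are
$\psi^{(j)}\in C_{0}^{\infty}(Q_{0})$ and a closed
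$\bZ^{d+1}$-periodic set $S\supset\partial Q_{0}$ such that each field
$\mu=\xi^{(j)}+\cD\psi^{(j)}$ is $e^{N_{1}h}$-regular and
$$
\kappa(\mu)\leq N_{1},\quad m(\mu)\geq1/N_{1}\quad\text{in }Q_{0},
\qquad\mu\leq-e^{\Theta h}\one\quad\text{in }Q_{0}\setminus S.
$$
Moreover, $|Q_{0}\cap S^{(2r)}|\leq N(d,\Theta)h/J$ for $r=e^{-N_{1}h}$.
The constant $N_{1}$ depends only on $d$.
\end{lemma}

Proof. {\em Step 1}. Put $M=\exp(3^{d+4}(\Theta+1))$,
$\theta_{0}=N'M/q$, and $\theta=N'M/q^{d}$, where $N'=N'(d)$ is large.
Let $g$ and $f$ be the mollifications, with radii $\theta_{0}/4$ and
$\theta/4$, of the functions
$$
5(1-\theta_{0}-y)^{+}I_{y>\theta_{0}/2}\quad\text{and}\quad
10\big(y(1-y)-\theta/3\big)^{+}
$$
of $y\in\bR$. They are nonnegative, bounded by $5$, and supported in
$(0,1)$. Furthermore,
$$
g'\leq N/\theta_{0},\qquad g'\leq0\ \text{ on }[\theta_{0},1],
$$
$$
f''\leq N/\theta,\qquad f''\leq0\ \text{ on }[\theta,1-\theta],\qquad
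f\leq N\theta\ \text{ outside }[\theta,1-\theta].
$$
On $[1/4,3/4]$ we have $f,g\geq1$ and $f'',g'\leq-2$.

By a {\em box\/} we mean a translate of $[0,T]\times[0,s]^{d}$ with
$1/2\leq T/s^{2}\leq2$. In a box we use the coordinates $y_{0}=t/T$,
$y_{i}=x^{i}/s$, and define
$$
\phi=Ms^{2}g(y_{0})f(y_{1})\cdots f(y_{d}),\qquad\nu=-\one+\cD\phi.
$$
Call $[\theta_{0},1]\times[\theta,1-\theta]^{d}$ the core of the box and
the rest its frame. Divide the core into $9$ equal parts in time and $3$
equal parts in each space direction. Then $\nu\leq-\one$ on all these
$3^{d+2}$ pieces, and $\nu\leq-M\one$ on the central one.

On the frame we have $\nu\leq\xi/2$, where $\xi$ depends on how many of
$y_{1},\dots,y_{d}$ lie outside $[\theta,1-\theta]$:

if none, then $\xi=(q,-1,\dots,-1)$;

if only $y_{i}$, then $\xi_{i}=q^{d}$ and the other entries are $-1$;

if at least two, then $\xi=(-1,NM,\dots,NM)$.

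\noindent
In the last two cases we have used that
$\partial_{t}\phi\leq NM\theta/\theta_{0}=NMq^{1-d}\leq1/2$. All these
$\xi$ satisfy the assumptions of Lemma \ref{clean} and have
$\kappa(\xi)\leq N$. The integral of $Z(\xi)$ over the frame, divided by
the volume of the box, is at most
\begin{equation}\label{cost}
\theta_{0}q+2d\theta q^{d}+N\theta^{2}(NM)^{d}\leq NM.
\end{equation}

{\em Step 2}. Fix $j$. We construct $h$ generations of boxes. Each box
carries a weight $w$ such that the current field is at most $-w\one$ on
it. Generation zero consists of the cubes obtained by applying Lemma
\ref{clean} to $\xi^{(j)}$, with weight $1$. Since $Z(\xi^{(j)})\leq h$,
they miss a set of measure at most $Nh/J$.

Given a box of side $s$ and weight $w$, add $w\phi$. The pieces of the
core go to the next generation, the central one with weight $Mw$ and the
others with weight $w$. Cover the frame by a grid of cubes of side $s/J$,
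and drop those which do not lie in a single region of constancy of $\xi$.
Into each remaining cube insert $w/2$ times the function of Lemma
\ref{clean}. The cubes provided by that lemma go to the next generation
with weight $w/2$. By \eqref{cost}, the fraction of the box which is lost
is at most $NM/J$. We also drop any cube whose line of descent has passed
through frames $2d^{2}$ times. Since $h\theta_{0}\to0$ as $q\to\infty$,
the ratios $T/s^{2}$ stay in $[1/2,2]$.

For a uniformly distributed point of a box, the probability of falling in
the frame is at most $NM/q$, and that of falling in the central piece is
at least $3^{-d-3}$. Hence the measure lost through repeated visits to
frames is at most $(NMh/q)^{2d^{2}}\leq1/J$. By the exponential bound for
Bernoulli trials, the boxes of generation $h$ with fewer than $3^{-d-4}h$
central pieces in their line of descent have total measure at most
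$e^{-h/N}\leq1/J$. We drop them too. The remaining boxes of generation $h$
have weights at least $2^{-2d^{2}}e^{(\Theta+1)h}\geq e^{\Theta h}$, and
they fill $Q_{0}$ up to measure $NMh/J$.

{\em Step 3}. Let $\psi^{(j)}$ be the sum of all functions added. All
sides are at least $4^{-h}(e^{-h}/J)^{2d^{2}+1}\geq e^{-Nh}$, where $N$
does not depend on $\Theta$. Take a point, and let $w$ be the weight of
the last box containing it ($w=1$ if there is none). By the monotonicity
of $\kappa$ and $m$, at this point $\kappa(\mu)\leq N$ and
$m(\mu)\geq w/4\geq1/N$. The earlier boxes containing the point have
weights at most $2^{2d^{2}}w$. Hence each of them contributes at most
$e^{Nh}w$ to the first derivatives of $\mu$, the factors depending on $M$
being absorbed because $q$ is large. Thus $\mu$ is $e^{Nh}$-regular.

Finally, remove from $\bar Q_{0}$ the interiors of the remaining boxes,
take the union of the resulting sets over $j$, and extend it
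periodically. This is $S$. If $N_{1}$ is large, passing to $S^{(2r)}$ adds
at most a fraction $1/J$ of each box. \qed

\section{Growth on the remaining set}\label{sec4}

On $S$ we shall have to sacrifice a constant factor in $\kappa$ for both
fields. We cannot afford this if $\kappa$ is already close to its upper
limit. The next lemma resets $\kappa$ to $1$ on a set of density $\eta$,
at a cost of order $\eta$ elsewhere.

\begin{lemma}\label{reset}
Let $\zeta$ be a smooth $\bZ^{d+1}$-periodic function with values in
$[0,1]$, such that $|Q_{0}\cap\{\zeta\ne0\}|\leq\eta$, where
$1/J\leq\eta\leq1/q$. Assume that its derivatives of each order $n$ are
bounded by $N(d,n)\Lambda^{n}$, where $\Lambda\geq q$. Let $E$ be compact,
and let $\lambda$ be a $1$-regular field in $E^{(3)}$ with
$\kappa(\lambda)\leq\ell\leq\bar\ell$. Put $s=\Lambda^{-N_{2}}$ with a
suitable $N_{2}=N_{2}(d)$. Then there is
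$\varphi\in C_{0}^{\infty}(E^{(2)})$ such that $\mu=\lambda+\cD\varphi$ is
$\Lambda^{N}$-regular and

{\rm(a)} $\kappa(\mu)\leq\ell+N(d,\bar\ell)\eta$ and
$m(\mu)\geq q^{-N}m(\lambda)$;

{\rm(b)} $\kappa(\mu)=1$ at the points of $E^{(1)}$ where
$\zeta(t/s^{2},x/s)=1$;

{\rm(c)} $\mu=\lambda$ wherever $\sigma(\lambda)\leq q^{1/3}$.
\end{lemma}

Proof. In this proof multiplicative constants may depend on $\bar\ell$.
Put $c=2\bar\ell$ and $\gamma=c^{-3}$.

We first solve a problem on the torus $\bR^{d+1}/\bZ^{d+1}$. Take constant
vectors $a,a'\in\cA_{c}$ with $1/c\leq a'_{i}/a_{i}\leq c$. For
$g\in L_{2}$ with mean $\bar g$, let $\Phi$ be the periodic solution with
mean zero of $a\cdot\cD\Phi=g-\bar g$, and set
$Tg=(a-\gamma a')\cdot\cD\Phi$. At a nonzero frequency $(\tau,\xi)$ the
operator $T$ acts as multiplication by $1-\gamma\omega$, where
$$
\omega=\frac{i\tau-\sum_{j\geq1}a'_{j}\xi_{j}^{2}}
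{i\tau-\sum_{j\geq1}a_{j}\xi_{j}^{2}},\qquad
\operatorname{Re}\omega\geq1/c,\qquad|\omega|\leq c.
$$
Hence $\|T\|^{2}\leq1-c^{-4}$, and the equation $g=\zeta(Tg-1)$ has a
unique solution. It satisfies $\|g\|_{L_{2}}\leq N\eta^{1/2}$ and vanishes
where $\zeta$ does. Therefore, for the corresponding $\Phi$ and for
$b=(1-\zeta)a+\zeta\gamma a'$,
\begin{equation}\label{cell}
b\cdot\cD\Phi=-\zeta-\bar g,\qquad|\bar g|\leq N\eta.
\end{equation}

The operator $T$ commutes with differentiation, and
$\|(I-\zeta T)^{-1}\|\leq N$. The multipliers which define $Tg$ and
$\Phi$, and their derivatives in $a$ and $a'$, are bounded by powers of
$q$. By differentiating the equation for $g$ repeatedly and using the
Sobolev embedding theorem, we see that $\Phi=\Phi(y;a,a')$ is smooth, and
that its derivatives up to order three in all arguments are bounded by
$\Lambda^{N}$.

Now let $\varepsilon=N'\eta$, with $N'=N'(d,\bar\ell)$ to be chosen. Glue
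together the vectors of Lemma \ref{select} by a partition of unity, taking
them in $\cA_{1}$ whenever that lemma allows it. This gives a function
$a(z)\in\cA_{\ell(1+3\varepsilon)}$ which satisfies \eqref{slack} in
$E^{(2)}$. Define $a^{*}(z)\in\cA_{1}$ by the same partition of unity,
after replacing the spatial entries of each vector with the nearest points
of $[q^{-d},q]$. Let $a'=a+\chi(a^{*}-a)$, where
$\chi\in C_{0}^{\infty}(E^{(2)})$ is a standard cut-off function equal to
$1$ on $E^{(1)}$. The derivatives of $a$ and $a'$ up to order three are
bounded by $q^{N}$, and $a'=a$ near every point where
$\sigma(\lambda)\leq q^{1/3}$.

Let $\hat\lambda$ be the mollification of $\lambda$ with radius
$q^{-d-3}/J$. Set $y=(t/s^{2},x/s)$ and
$$
f=\gamma(a'-a)\cdot\hat\lambda,\qquad
\varphi(z)=s^{2}f(z)\Phi(y;a(z),a'(z)).
$$
Then (c) holds. Since $\|\lambda\|_{a}\geq q^{-d-1}m(\lambda)$, we have
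$$
|f|\leq N\|\lambda\|_{a},\qquad
|f-\gamma(a'-a)\cdot\lambda|\leq\eta\|\lambda\|_{a}.
$$
Also $|\cD\varphi-f\cD_{y}\Phi|\leq s\Lambda^{N}m(\lambda)$. We choose
$N_{2}$ so that the scalar product of this difference with $b$ is at most
$\eta\|\lambda\|_{a}$. Now
$b\cdot\lambda=b_{0}\,a\cdot\lambda+\zeta\gamma(a'-a)\cdot\lambda$ and
$b_{0}\geq\gamma$. Hence \eqref{slack} and \eqref{cell} give
$$
b\cdot\mu\leq(-\gamma\varepsilon/4+N\eta)\|\lambda\|_{a}
\leq-\eta\|\lambda\|_{a}
$$
if $N'$ is large enough. It follows that $m(\mu)\geq q^{-N}m(\lambda)$.
The vector $b/b_{0}$ is a convex combination of $a$ and $a^{*}$, and it
equals $a^{*}$ where $\chi=\zeta=1$. This proves (a) and (b). The
regularity follows because the first derivatives of $\mu$ are bounded by
$s^{-2}\Lambda^{N}m(\lambda)$. \qed

\smallskip
Next we divide the whole space between the two fields. This takes three
variables, $t$, $x^{1}$, and $x^{2}$. Let $\omega$ be the $1$-periodic
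extension of a smooth even probability density on $\bR$ supported in
$(-1/100,1/100)$. For functions of $y=(y_{0},y_{1},y_{2})$ we regard
$y_{0}$ as time.

\begin{lemma}\label{profile}
For each sufficiently large $p$ there is a smooth $\bZ^{3}$-periodic
function $\Phi(y)$ with $0<\Phi\leq e^{p/4}$ such that

{\rm(a)} its derivatives of order $n\leq3$ are bounded by $Np^{4n}\Phi$;

{\rm(b)} $\max\big(\Phi(y),\Phi(y+(\frac12,\frac12,\frac12))\big)
\geq e^{p/16}/2$ for all $y$;

{\rm(c)} if $\Phi(y)>8e^{-p/25}$, then for some $j\in\{0,1,2\}$ we have
$\omega(y_{j})=0$ and $\cD_{j}\Phi(y)\leq-p^{-2}\Phi(y)$.
\end{lemma}

Proof. Let $v$ be the convolution of the above density with the periodic
extension of the function $\tau(1-\tau)$, $\tau\in[0,1]$. Then
$$
v''=2\omega-2,\quad|v'|\leq1,\quad0\leq v\leq1/4,\quad
v(\tau)+v(\tau+1/2)\geq1/4,
$$
and $v\leq1/50$ where $\omega\ne0$. Put $v_{1}=v_{2}=v$, and let $v_{0}$
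be a periodic function with $v_{0}'=(\omega-1)/4$ and
$0\leq v_{0}\leq1/4$. With $\beta=p^{3}$ define
$$
f_{j}=e^{p(v(y_{j})-1/16)},\quad F=f_{0}+f_{1}+f_{2},\quad
\Phi_{j}=e^{v_{j}(y_{j})}(F-f_{j}),
$$
$$
\Phi=\big(\Phi_{0}^{-\beta}+\Phi_{1}^{-\beta}
+\Phi_{2}^{-\beta}\big)^{-1/\beta},\qquad
\pi_{j}=(\Phi/\Phi_{j})^{\beta}.
$$
The numbers $\pi_{j}$ add up to $1$, and
$\Phi\leq\min_{j}\Phi_{j}\leq\frac23e^{1/4}F\leq e^{p/4}$. The derivatives
of order $n$ of $\log\Phi_{j}$ are bounded by $Np^{n}$, which gives (a).
At one of the two points in (b) at least two coordinates satisfy
$v\geq1/8$. There all $\Phi_{j}\geq e^{p/16}$, and (b) follows.

Assume that $\Phi>8e^{-p/25}$. If $\pi_{j}\geq p^{-2}$, then
$F-f_{j}\leq\Phi_{j}\leq p^{2/\beta}\Phi\leq7F/8$. Hence
$f_{j}\geq F/8>e^{-p/25}$, which forces $\omega(y_{j})=0$.

If $\pi_{1},\pi_{2}<p^{-2}$, this applies to $j=0$, and
$$
\frac{\cD_{0}\Phi}{\Phi}=\sum_{i}\pi_{i}\frac{\cD_{0}\Phi_{i}}{\Phi_{i}}
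\leq-\frac{\pi_{0}}{4}+\frac{2}{p}\leq-p^{-2}.
$$
Otherwise take $j\in\{1,2\}$ with $\pi_{j}\geq p^{-2}$, and let primes
denote derivatives in $y_{j}$. Direct differentiation gives
$$
\frac{\Phi''}{\Phi}=\sum_{i}\pi_{i}\frac{\Phi_{i}''}{\Phi_{i}}
-(\beta+1)\sum_{i<l}\pi_{i}\pi_{l}
\Big(\frac{\Phi_{i}'}{\Phi_{i}}-\frac{\Phi_{l}'}{\Phi_{l}}\Big)^{2}.
$$
Here $\Phi_{j}'/\Phi_{j}=v'$ and $\Phi_{j}''/\Phi_{j}=(v')^{2}-2\leq-1$.
For $i\ne j$, with $s_{i}=f_{j}/(F-f_{i})\in[1/8,1]$, we have
$\Phi_{i}'/\Phi_{i}=s_{i}pv'$ and
$\Phi_{i}''/\Phi_{i}\leq s_{i}(pv')^{2}$. Since $\beta\pi_{j}\geq p$,
$$
\frac{\Phi''}{\Phi}\leq-\pi_{j}+(v')^{2}\sum_{i\ne j}\pi_{i}
\big[s_{i}p^{2}-p(s_{i}p-1)^{2}\big]\leq-p^{-2}
$$
for large $p$. \qed

\begin{lemma}\label{net}
Let $p$ be an integer with $100d\log q\leq p\leq q^{1/10}$. Let $E$ be
compact, and let $\lambda^{1},\lambda^{2}$ be $R$-regular fields in
$E^{(2/R)}$ with $\kappa(\lambda^{k})\leq\bar\ell$. Then there are
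$\varphi^{k}\in C_{0}^{\infty}(E^{(1/R)})$ such that the fields
$\mu^{k}=\lambda^{k}+\cD\varphi^{k}$ are $q^{N}R$-regular and

{\rm(a)} $\kappa(\mu^{k})\leq N(d,\bar\ell)$ and
$m(\mu^{k})\geq q^{-4}m(\lambda^{k})$;

{\rm(b)} $\sigma(\mu^{k})\leq Np^{10}\sigma(\lambda^{k})$ wherever
$\sigma(\lambda^{k})\leq q$;

{\rm(c)} at each point of $E$ there is a $k$ for which
$m(\mu^{k})\geq e^{p/20}m(\lambda^{k})$ and $\sigma(\mu^{k})\leq Np^{10}$.
\end{lemma}

Proof. Let $R=1$. The two fields are treated alike, except that we put
$y=(t/\varepsilon^{2},x^{1}/\varepsilon,x^{2}/\varepsilon)$ for the first
one and add $(\frac12,\frac12,\frac12)$ to this $y$ for the second one.
Here $\varepsilon=q^{-N}$ with a large $N$. We drop the index $k$ and write
$m,X,Y$ for $m(\lambda),X(\lambda),Y(\lambda)$.

Let $e_{0}=1$ and $e_{i}=q$ for $i\geq1$, so that
$Y=\max_{i}e_{i}\lambda_{i}^{-}$. Put $c=(d+1)\bar\ell^{2}$ and
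$n_{i}=X/(ce_{i})$. By \eqref{XY},
\begin{equation}\label{ni}
e_{i}n_{i}=X/c\leq Y,\qquad n_{i}\leq X\leq|\lambda|.
\end{equation}
Let $b_{j}$ and $\hat m$ be the mollifications with radius $q^{-6}$ of
$(\lambda_{j}+n_{j})^{+}$ and $m$. They differ from these functions by at
most $Nq^{-6}m$. Take standard cut-off functions
$\chi_{1}\in C_{0}^{\infty}(E^{(1/2)})$ and
$\chi_{2}\in C_{0}^{\infty}(E^{(1)})$, equal to $1$ on $E$ and on
$E^{(1/2)}$, respectively. With $v,v_{0}$ from the preceding proof, set
$G=\hat m\chi_{1}^{p}\Phi(y)$ and
$$
\varphi=\varepsilon^{2}G+\varepsilon^{2}\chi_{2}
\big[4b_{0}v_{0}(y_{0})+\tfrac12b_{1}v(y_{1})+\tfrac12b_{2}v(y_{2})\big].
$$

Since $\Phi\leq e^{p/4}$, we have
$\chi_{1}^{p-3}\Phi\leq e^{3}\chi_{1}^{p}\Phi+1$, as is seen by
considering the cases $\chi_{1}\geq1/e$ and $\chi_{1}<1/e$. Hence the
terms of $\cD\varphi$ in which $\hat m$, $b_{j}$, or a cut-off function is
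differentiated are bounded by $\varepsilon q^{N}(m+G)$. For a suitable
$\varepsilon$ we obtain
\begin{equation}\label{mu}
\mu_{j}=\lambda_{j}+\chi_{2}(\lambda_{j}+n_{j})^{+}(\omega(y_{j})-1)
+G\,\frac{\cD_{j}\Phi}{\Phi}+r_{j},\qquad|r_{j}|\leq q^{-5}(m+G),
\end{equation}
where the two middle terms are absent for $j>2$. Similarly, the first
derivatives of $\mu$ are bounded by $q^{N}(m+G)$.

{\em Case 1: $G\leq q^{-3}m$}. The last two terms in \eqref{mu} add up to
at most $q^{-2}m$ in absolute value. If $e_{l}\lambda_{l}^{-}=Y$, then
$(\lambda_{l}+n_{l})^{+}=0$ by \eqref{ni}. Therefore $Y(\mu)\geq Y/2$ and
$m(\mu)\geq m/(2q)$. Also $X(\mu)\leq NX+m$.

{\em Case 2: $G>q^{-3}m$}. Then $\chi_{2}=1$, $\Phi>8e^{-p/25}$, and
$|r_{i}|\leq p^{-2}G/2$. With $j$ from Lemma \ref{profile}(c) we get
\begin{equation}\label{case2}
\mu_{j}\leq-n_{j}-p^{-2}G/2,\qquad
\mu_{i}\leq N(\lambda_{i}^{+}+n_{i}+p^{8}G)\quad\text{for all }i.
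\end{equation}
Thus $Y(\mu)\geq X/c+e_{j}p^{-2}G/2$. If $j\geq1$, we use that
$X(\mu)\leq N(X+p^{8}G)$ and $e_{j}=q\geq p^{10}$. If $j=0$, then
$\mu_{0}<0$, so that $X(\mu)\leq N(X+q^{-d}p^{8}G)$.

In both cases $X(\mu)\leq NcY(\mu)$ and $m(\mu)\geq q^{-4}(m+G)$. This
proves (a) and the regularity.

To prove (b), note that $\max_{i}\mu_{i}\leq N(|\lambda|+p^{8}G)$
everywhere. Suppose that $\sigma(\lambda)\leq q$ and $\lambda_{l}=-m$.
Then $n_{l}\leq m$. Indeed, for $l\geq1$ we have $n_{l}\leq Y/q$, and for
$l=0$ we have $X\leq q^{-d}|\lambda|$. By \eqref{mu}, $\mu_{l}\leq-m/2$
unless $G\geq m/(Np^{8})$, and then \eqref{case2} applies. Hence
$m(\mu)\geq(m+p^{8}G)/(Np^{10})$, which gives (b).

Finally, at each point of $E$ Lemma \ref{profile}(b) shows that for one of
the two fields $G\geq e^{p/16}m/4\geq q^{d+2}m\geq|\lambda|$. For this
field \eqref{case2} gives (c). \qed

\smallskip
{\bf Proof of Lemma \ref{step}}. We may assume that $R=1$. Two successive
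applications of Lemma \ref{net} to fields with $\kappa\leq N_{1}$ produce
fields with $\kappa$ bounded by a constant depending only on $d$. We call
this constant $\ell_{0}$ and assume that $\ell_{0}\geq N_{1}$.

Take $S$ and $r$ from Lemma \ref{block}, and take a periodic cut-off
function $\zeta$ equal to $1$ on $S^{(r)}$ and to $0$ outside $S^{(2r)}$.
Apply Lemma \ref{reset} to both fields, with $\bar\ell=2\ell_{0}$,
$\Lambda=r^{-2}$, and $\eta=N(d,\Theta)h/J$. Let $s$ be as in that lemma.

Consider the grid of cubes of side $s$ with a vertex at the origin, and
let $F$ be the union of those which meet $E$. In each of them choose a
point of $E$ and an index $k$ such that
$\sigma(\lambda^{k})\leq\sigma_{0}^{2}$ at this point. Let $w$ be half the
value of $m(\lambda^{k})$ there. Then, for some $j$, on the whole cube
$$
\lambda^{k}\leq w\xi^{(j)},\qquad m(\lambda^{k})\leq4w.
$$
In particular, by Lemma \ref{reset}(c) the $k$th field has not been
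changed on this cube. We change it by inserting $w\psi^{(j)}$.

Denote the resulting fields by $\nu^{1},\nu^{2}$, and let
$\Sigma=\{(t,x)\in F:(t/s^{2},x/s)\in S\}$. By Lemmas \ref{block} and
\ref{reset}, these fields are $R'$-regular with $R'=e^{Nh}$, where $N$
does not depend on $\Theta$. We may assume that $R'\geq4/(sr)$.
Furthermore,

(i) $\kappa(\nu^{k})\leq\ell+N\eta$ and
$m(\nu^{k})\geq q^{-N}m(\lambda^{k})$ everywhere;

(ii) $\kappa(\nu^{k})\leq N_{1}$ in $\Sigma^{(sr)}$ for both $k$;

(iii) at each point of $F\setminus\Sigma$, for some $k$, we have
$\sigma(\nu^{k})=1$ and $m(\nu^{k})\geq e^{\Theta h}m(\lambda^{k})/4$;

(iv) outside $F$ we have $\nu^{k}=\lambda^{k}$ wherever
$\sigma(\lambda^{k})\leq\sigma_{0}$.

Now apply Lemma \ref{net} to the set $\Sigma$ with
$p=\lceil20\Theta h\rceil$. Then apply it again, with
$p=\lceil100d\log q\rceil$, to the closure $\Sigma'$ of $\Sigma^{(1/R')}$.
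Both applications take place inside $\Sigma^{(sr)}$, so that there
$\kappa\leq\ell_{0}\leq\ell$ afterwards. Elsewhere the fields are
unchanged. Together with (i), this gives (a) and the required regularity.

The growth of $m$ asserted in (c) comes from the first application on
$\Sigma$, and from (iii) on $E\setminus\Sigma$. In the second application
$Np^{10}\leq\sigma_{0}$, so that $\min_{k}\sigma(\mu^{k})\leq\sigma_{0}$
on $\Sigma'$. Outside $\Sigma'$ the first application changes nothing, and
the second one multiplies any value $\sigma\leq q$ by at most
$\sigma_{0}$. Hence (iii) gives the rest of (c), and (iii) and (iv) give
(b). \qed

\section{Estimating the exponent from above}

Theorem \ref{pair} will give a solution whose oscillation hardly decreases
over a long but finite range of scales. To pass to all scales we use the
following fact.

\begin{lemma}\label{spectral}
Let $T$ be an operator in a complex Hilbert space with finite trace norm
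$\|T\|_{1}$ and with spectral radius at most $1-2\gamma$, where
$0<\gamma<1/2$. Then
$\|T^{n}\|\leq(1+\gamma)^{-n}\exp(4\|T\|_{1}/\gamma)$ for all $n\geq0$.
\end{lemma}

Proof. Let $\nu_{j}$ be the eigenvalues of $T$, counted with algebraic
multiplicity. We use Weyl's inequality $\sum_{j}|\nu_{j}|\leq\|T\|_{1}$
and the estimate
$$
\|(I-wT)^{-1}\|\prod_{j}|1-w\nu_{j}|\leq e^{|w|\,\|T\|_{1}},
$$
valid whenever the inverse exists (see Section II.3 and Theorem V.5.1 of
\cite{GK}). If $|w|=1+\gamma$, then $|w\nu_{j}|\leq1-\gamma$, so that
$|1-w\nu_{j}|\geq\exp(-|w\nu_{j}|/\gamma)$. Hence on this circle
$\|(I-wT)^{-1}\|\leq\exp(4\|T\|_{1}/\gamma)$. It remains to apply Cauchy's
inequality to the series $\sum_{n}w^{n}T^{n}$. \qed

\smallskip
{\bf Proof of Theorem \ref{example}}. Take $R$, $\varphi^{k}$, and
$\lambda^{k}$ from Theorem \ref{pair}, with $A=A(d)$ to be chosen. The
constants below do not depend on $A$. We work in
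$\Omega_{+}=\{t\geq0\}\setminus\{(0,0)\}$, which is covered by the images
of $E=E_{1}\cup E_{2}$ under the powers of $\delta$. Adding constants, we
arrange that $\min_{\Omega_{+}}\varphi^{k}=0$. Put
$$
\tau=R^{A-3},\qquad V_{k}=\Omega_{+}\cap\{\varphi^{k}\leq\tau\}.
$$

{\em Step 1. The operator}. Let $z\in E$, and choose $k$ such that
$m(\lambda^{k}(z))\geq R^{A}$. Put $r=1/(20R)$. For some $j$ we have
$\cD_{j}\varphi^{k}\leq-R^{A}/2$ within distance $2r$ of $z$. Take
$z'\in\Omega_{+}$ within distance $r$ of $z$. If $j=0$, integrate forward
from $z'$ over a time interval of length $r^{2}$. If $j\geq1$, consider
the second difference at $z'$ in the variable $x^{j}$ with step $r$. Since
$\varphi^{k}\geq0$ in $\Omega_{+}$, in both cases
$\varphi^{k}(z')\geq r^{2}R^{A}/4>\tau$. Thus the $r$-neighborhood of $z$
misses $V_{k}$. In particular, $V_{1}$ and $V_{2}$ are disjoint.

Apply Lemma \ref{select}, after a dilation and with $\varepsilon=1/10$, to
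the other field $\lambda^{3-k}$ at $z$. Since $R$ exceeds any fixed power
of $q$, the resulting inequality holds within distance $R^{-2}$ of $z$.
Glue these vectors together by a $\delta$-invariant partition of unity. We
obtain a smooth $\delta$-invariant function
$a:\Omega_{+}\to\cA_{3\ell_{0}}$, whose derivatives of order $n$ are
bounded by $N(d,n)R^{4n}$ for $\rho\geq1/100$. The operator $L=a\cdot\cD$
satisfies
\begin{equation}\label{super}
L(\varphi^{k}-\log\rho)\leq0\quad\text{in}\quad V_{k},\qquad k=1,2.
\end{equation}

{\em Step 2. Slow decay over many scales}. Let $\partial'C_{1}$ be the
union of $\{1\}\times B_{1}$ and $[0,1]\times\partial B_{1}$. For $g$
continuous on $\partial'C_{1}$, let $u_{g}$ be the solution of $Lu=0$ in
$C_{1}$ which equals $g$ on $\partial'C_{1}\cap\{t>0\}$. It exists, is
unique, and obeys the maximum principle, because the coefficients are
smooth for $t>0$ and the problem is solved in the direction of decreasing
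$t$. Put $G=C_{1}\setminus\bar C_{1/2}$ and
$$
Tg=u_{g}\circ\delta^{-1}\big|_{G}.
$$

At any point of $\delta^{-1}G$ we can apply the interior Schauder
estimates in the translate of $C_{R^{-6}}$ based at this point. After a
dilation and a linear change of $x$ with distortion at most $q^{N}\leq R$,
the operator there becomes close to $\partial_{t}+\Delta$, with bounded
derivatives of the coefficients. Hence
\begin{equation}\label{smooth}
\|Tg\|_{C^{2d+3}(\bar G)}\leq R^{N}\sup|g|.
\end{equation}
Since $\partial'C_{1}\subset\bar G$, the operator $T$ can be iterated. By
the invariance of $a$ we have $u_{Tg}=u_{g}\circ\delta^{-1}$ in $C_{1}$.

Choose a continuous $g$ with values in $[0,1]$, equal to $1$ on $V_{1}$
and to $0$ on $V_{2}$. In $\bar C_{1}\setminus\{(0,0)\}$ set
$$
w_{k}=1-\tau^{-1}\big(\varphi^{k}+\log(2/\rho)\big).
$$
Here $\rho\leq2$, so that $w_{k}\leq1$ and $\{w_{k}>0\}\subset V_{k}$. By
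\eqref{super} and the maximum principle on the set $\{w_{k}>0\}$, we have
$u_{g}\geq w_{1}$ and $1-u_{g}\geq w_{2}$. On $\delta^{-n}G$ the infimum
of each $\varphi^{k}$ is zero, and $\log(2/\rho)\leq2n+3$. Therefore
\begin{equation}\label{slow}
\osc_{G}T^{n}g\geq1-2(2n+3)/\tau\geq1/2,\qquad1\leq n\leq\tau/10.
\end{equation}

{\em Step 3. An eigenfunction}. Let $H$ be the quotient of the complex
Sobolev space $W^{d+1}_{2}(G)$ by the constants. Then
$\osc_{G}f\leq N\|f\|_{H}$, and $T$ acts in $H$ because it preserves
constants. The set $G$ is a bounded Lipschitz domain in $\bR^{d+1}$. Hence
the singular numbers of the embedding
$W^{2d+3}_{2}(G)\subset W^{d+1}_{2}(G)$ are $O(j^{-(d+2)/(d+1)})$, and
this embedding is of trace class. By \eqref{smooth}, there is
$N_{3}=N_{3}(d)$ such that
$$
\|T\|_{1}\leq R^{N_{3}},\qquad\|Tg\|_{H}\leq R^{N_{3}}.
$$
We now fix $A=N_{3}+7$, so that $\tau=R^{N_{3}+4}$.

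Suppose that the spectral radius of $T$ in $H$ is at most $1-2/R$. Then
Lemma \ref{spectral} with $\gamma=1/R$ shows that for
$n=\lfloor\tau/10\rfloor$
$$
\osc_{G}T^{n}g\leq NR^{N_{3}}(1+1/R)^{1-n}\exp(4R^{N_{3}+1})<1/2,
$$
contrary to \eqref{slow}. Hence $T$ has an eigenvalue $\nu$ with
$|\nu|>1-2/R$. Let $f$ represent a corresponding eigenvector. Then $Tf$ is
not constant, so neither is $u=u_{f}$. Moreover,
$u\circ\delta^{-1}=\nu u+\text{const}$ in $C_{1}$. It follows that the
oscillation of $u$ over $C_{2^{-n}}$ is $|\nu|^{n}$ times its oscillation
over $C_{1}$. This is the assertion of the theorem, with
$\alpha=-\log_{2}|\nu|\leq4/R\leq e^{-J/N}$. \qed

\begin{remark}
The sets $V_{k}$ are the traps mentioned in the introduction. Start the
space-time diffusion with generator $L$ at a zero $z$ of $\varphi^{k}$,
and let $\rho_{1}=\rho(z)e^{\sqrt\tau}$. By \eqref{super} and It\^o's
formula, $\varphi^{k}+\log(\rho_{1}/\rho)$ is a nonnegative
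supermartingale until the process leaves $V_{k}\cap\{\rho<\rho_{1}\}$.
Hence, with probability at least $1-\tau^{-1/2}$, the process stays in
$V_{k}$ until $\rho$ has grown by the factor $e^{\sqrt\tau}$, which is
doubly exponential in $J$.
\end{remark}

\begin{remark}
The restriction $d\geq2$ is necessary. If $d=1$, then $u_{x}$ satisfies a
divergence form equation and is locally bounded, so that $\alpha(1,K)=1$
for all $K$. For $d\geq2$ our argument does not show whether
$K^{-d^{2}/(d+1)}\log\alpha(d,K)$ has a limit as $K\to\infty$.
\end{remark}

\begin{thebibliography}{99}

\bibitem{CFM} S. Conti, D. Faraco, and F. Maggi, {\em A new approach to
counterexamples to $L^{1}$ estimates: Korn's inequality, geometric
rigidity, and regularity for gradients of separately convex functions},
Arch. Ration. Mech. Anal. 175 (2005), 287--300.

\bibitem{Co} H.O. Cordes, {\em \"Uber die erste Randwertaufgabe bei
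quasilinearen Differentialgleichungen zweiter Ordnung in mehr als zwei
Variablen}, Math. Ann. 131 (1956), 278--312.

\bibitem{GK} I.C. Gohberg and M.G. Krein, {\em Introduction to the theory
of linear nonselfadjoint operators}, Amer. Math. Soc., Providence, RI,
1969.

\bibitem{Gu} A. Guerra, {\em On the sharp H\"older exponent in the
De Giorgi--Nash--Moser theory}, arXiv:2606.28244.

\bibitem{KL} J. Kim and S.-C. Lee, {\em Quantitative bounds for H\"older
exponents in the Krylov--Safonov and Evans--Krylov theories},
arXiv:2512.21025.

\bibitem{Kr76} N.V. Krylov, {\em Sequences of convex functions and
estimates of the maximum of the solution of a parabolic equation},
Siberian Math. J. 17 (1976), 226--236.

\bibitem{Kr12} N.V. Krylov, {\em Some $L_{p}$-estimates for elliptic and
parabolic operators with measurable coefficients}, Discrete Contin. Dyn.
Syst. Ser. B 17 (2012), 2073--2090.

\bibitem{KS} N.V. Krylov and M.V. Safonov, {\em A certain property of
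solutions of parabolic equations with measurable coefficients},
Math. USSR-Izv. 16 (1981), 151--164.

\bibitem{LST} N.Q. Le, Q. Sun, and H.V. Tran, {\em Unbounded variation
solutions for uniformly elliptic equations in nondivergence form in
dimension three}, arXiv:2608.13380.

\bibitem{Mo} C. Mooney, {\em A proof of the Krylov--Safonov theorem
without localization}, Comm. Partial Differential Equations 44 (2019),
681--690.

\bibitem{MS} S. M\"uller and V. \v{S}ver\'ak, {\em Convex integration for
Lipschitz mappings and counterexamples to regularity}, Ann. of Math. 157
(2003), 715--742.

\bibitem{Sa88} M.V. Safonov, {\em Unimprovability of estimates of H\"older
constants for solutions of linear elliptic equations with measurable
coefficients}, Math. USSR-Sb. 60 (1988), 269--281.

\bibitem{Sa99} M.V. Safonov, {\em Nonuniqueness for second-order elliptic
equations with measurable coefficients}, SIAM J. Math. Anal. 30 (1999),
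879--895.

\bibitem{Si} L. Silvestre, {\em Singular solutions to parabolic equations
in nondivergence form}, arXiv:2011.11678.

\bibitem{Wa} Y. Wang, {\em Small perturbation solutions for parabolic
equations}, Indiana Univ. Math. J. 62 (2013), 671--697.

\end{thebibliography}

\end{document}
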